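# Isoperimetry in high-dimensional rotation groups: An analysis of the phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the isoperimetric problem in the rotation group $SO(N)$ with its bi-invariant metric, for large $N$ and a fixed volume fraction $v$. The natural candidates are the caps, which are defined by an inequality on one matrix coefficient. We show that their optimality undergoes a sharp transition. Let $\Phi$ be the standard normal distribution function. If $\Phi(-1)<v<\Phi(1)$, the isoperimetric regions are exactly the caps for all sufficiently large $N$. If $v<\Phi(-1)$ or $v>\Phi(1)$, caps are not optimal, and the barycenter of every optimal region has rank tending to infinity. We also determine the isoperimetric profile at every fixed volume, with relative error $o(1/N)$. The proof combines an integral identity for the second fundamental form, a heat flow estimate, and a rigidity theorem near the caps.

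## 1 Introduction

This paper concerns the sets of least perimeter and prescribed volume in $SO(N)$. Such sets govern the concentration of functions of a random rotation, which is a basic tool in random matrix theory and high-dimensional geometry. On the sphere, they are the spherical caps. On the rotation group, one normally relies on a comparison through Ricci curvature, which gives the right order of magnitude but does not identify the optimal sets.

For large $N$, every normalized linear function $\operatorname{tr}(M^TU)$ of a random rotation $U$ is nearly Gaussian. The half-spaces defined by these functions all have the same perimeter to leading order, whether $M$ has rank one or rank $N$. Choosing among them requires a lower bound with relative precision $o(1/N)$. Proving exact optimality requires a further argument, on a manifold whose dimension grows with $N$. Our goal is to supply both steps.

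### 1.1 Related works

Gromov and Milman [12] applied the Lévy–Gromov inequality to the classical groups; see [19, 11] for later developments. In the normalization used below, the curvature bound gives perimeter at least $\sqrt{(N-2)/2}\,\varphi(\Phi^{-1}(v))$, where $\varphi=\Phi'$ [1]. This is smaller than the perimeter of a cap by a factor tending to $\sqrt2$.

Exact solutions are available in few homogeneous spaces. Ritoré and Ros [24] solved the problem in $SO(3)=\mathbb{RP}^3$, and Viana [25] treats real projective spaces. Barthe [4] treats products of spheres at half volume. Recent preprints address noncompact symmetric spaces of rank one [14] and the Heisenberg space [10]. We know of no published solution at a fixed volume fraction in $SO(N)$ for large $N$.

Several of our tools have earlier sources. The integral identity is a hypersurface version of Matsushima's Bochner formula [17, 20], and we use it in the manner of Bavard and Pansu [5]. The heat flow argument adapts [1, 7, 23]. The use of penalized minimizers follows Cicalese and Leonardi [8] and, for the barycenter, Barchiesi, Brancolini and Julin [2]. Testing stability with components of the normal goes back to Lawson and Simons [15], and is used in Gauss space in [18, 2, 3].

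### 1.2 Contributions

Our main contribution is to determine, apart from its two endpoints, the range of fixed volumes in which caps are optimal for large $N$. The proof has two parts:

- We prove a second-order isoperimetric inequality for arbitrary sets. Its correction term depends on the singular values of the barycenter, and changes sign at $v=\Phi(\pm1)$.
- We prove that an isoperimetric region is a cap if its normal is close on average to that of a cap and its mean curvature is below a threshold.

Section 2 fixes notation. Section 3 states the main results and develops the estimates behind them. Section 4 lists what remains open. The appendices contain the divergence computations, the heat flow argument, and the proofs of the main results.

## 2 Hypersurfaces in the rotation group

### 2.1 Mathematical setup and notation

Let $G=SO(N)$ with $N$ large, and put $\lambda=N-1$. We identify the tangent vector $U\xi$ with $\xi\in\mathfrak g=\mathfrak{so}(N)$, and use the metric $\langle\xi,\zeta\rangle=\frac12\operatorname{tr}\xi^T\zeta$. Volumes and areas are divided by the volume of $G$. We write $I(v)$ for the least perimeter at volume $v$, and $\tau=\Phi^{-1}(v)$.

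The Frobenius norm of a matrix is $\|\cdot\|$. The symbol $|\cdot|$ denotes the norms on $\mathbb R^N$ and $\mathfrak g$, and the Hilbert–Schmidt norm of operators on $\mathfrak g$. We write $a\wedge b=ab^T-ba^T$. Constants are independent of $N$, and limits are taken as $N\to\infty$.

If $\partial$ denotes entrywise differentiation, the connection is $\nabla_\xi X=\partial_\xi X+\frac12[\xi,X]$. The curvature tensor is $(\xi,\zeta,X)\mapsto-\frac14[[\xi,\zeta],X]$. For an orthonormal basis $(\xi_i)$ of $\mathfrak g$,
$$\sum_i\xi_iZ\xi_i=Z^T-(\operatorname{tr}Z)\,\mathrm{Id},\qquad \sum_i|[\xi_i,X]|^2=2(N-2)|X|^2.\tag{1}$$
The Ricci curvature is $(N-2)/2$. The first positive eigenvalue of $-\Delta$ is $\lambda$, and the next is $2(N-2)$. The first eigenspace consists of the functions $f_M(U)=\operatorname{tr}M^TU$.

For a symmetric matrix $k$, define $\hat k\xi=k\xi+\xi k$. With $Z=U^TM$,
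$$\nabla f_M=Z-Z^T,\qquad \nabla^2f_M=\hat k_M,\qquad k_M=-\tfrac12(Z+Z^T).\tag{2}$$

### 2.2 Symmetric operators on the Lie algebra

For a symmetric operator $B$ on $\mathfrak g$, put $S(B)=-\sum_i\xi_i\,(B\xi_i)$. Then
$$\langle B,\hat k\rangle=\operatorname{tr}kS(B),\qquad S(\hat k)=(N-2)k+(\operatorname{tr}k)\,\mathrm{Id},\qquad \operatorname{tr}\hat k=\lambda\operatorname{tr}k.$$
Thus there is a unique orthogonal decomposition $B=\hat k+W$ with $S(W)=0$. It satisfies
$$\|S(B)\|^2=(N-2)(|B|^2-|W|^2)+\frac{2(\operatorname{tr}B)^2}{\lambda},\qquad |\hat k|_{\rm op}\le2\|k\|\le\frac{2|B|}{\sqrt{N-2}}.\tag{3}$$
We also regard $B$ as a four-tensor on $\mathbb R^N$, and denote its totally antisymmetric part by $B^{\rm alt}$. Note that $\hat k^{\rm alt}=0$.

### 2.3 Isoperimetric regions and their boundaries

Isoperimetric regions exist, and their boundaries are smooth outside a closed set of Hausdorff codimension at least eight in $G$. The same regularity holds for the penalized minimizers used below, which are almost minimizers of perimeter with smooth prescribed mean curvature [16, 21].

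For such a set $\Omega$, let $\Sigma$ be the smooth part of its boundary. We write $\mathbb E$ and $\operatorname{Var}$ for the mean and variance with respect to area on $\Sigma$. Let $n$ be the outer unit normal and $A=\nabla n$, extended by $An=0$. Put
$$H=\operatorname{tr}A,\qquad q=|A|^2+\tfrac{N-2}2=|\partial n|^2,\qquad \Pi=-n^2,\qquad\rho=1-\tfrac12\operatorname{tr}\Pi^2\in[0,1].$$

Since $H$ is bounded, there are compactly supported cutoffs $0\le\chi_j\le1$ on $\Sigma$ with $\chi_j\to1$ almost everywhere and $\mathbb E|\nabla\chi_j|^2\to0$ [22, Lemma 3.1]. Hence $\mathbb E[\operatorname{div}_\Sigma V]=\mathbb E[H\langle V,n\rangle]$ for locally Lipschitz fields $V\in L^2$ with integrable divergence. We call $\Omega$ *admissible* if, in addition, $\mathbb Eq<\infty$. Every integration by parts on $\Sigma$ below is justified in this way. The barycenter $b=\int_\Omega U$ and the coordinate functions satisfy
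$$\operatorname{Per}(\Omega)\,\mathbb E[Un]=-\lambda b,\qquad\Delta_\Sigma U=-\lambda U+U\Pi-HUn.\tag{4}$$

An isoperimetric region is admissible, has constant $H$, and is stable [22]. That is,
$$\mathcal Q(\psi):=\mathbb E[|\nabla\psi|^2-q\psi^2]\ge0\quad\text{if }\mathbb E\psi=0,\tag{5}$$
for bounded locally Lipschitz $\psi$ with square integrable gradient. In particular,
$$\operatorname{Var}\psi\le\tfrac2{N-2}\,\mathbb E|\nabla\psi|^2.\tag{6}$$
Left-invariant fields are Killing fields, so $\Delta_\Sigma n=-qn$ entrywise. Finally, $I$ is continuous and concave, and $H$ is a supergradient of $I$ at $|\Omega|$ [5, 6].

### 2.4 Caps

A *cap* is a set $\{U:a^TUa'>\cos\theta\}$, where $a,a'$ are unit vectors. It is the preimage of a spherical cap under a Riemannian submersion $G\to S^{N-1}$. Its boundary has $H=(N-2)\cot\theta$, and $q$ equals
$$q_H:=N-2+\frac{H^2}{N-2}.$$

## 3 Perimeter analysis

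### 3.1 Main results

We first state the two main theorems; their proofs are completed in Appendix C. For a set $\Omega$ with barycenter $b$, define
$$p(\Omega)=\frac{\operatorname{tr}\,(b^Tb)^2}{\|b\|^4},$$
with $p=1$ if $b=0$. For $b\ne0$ we have $1/\operatorname{rank}b\le p\le1$, and $p=1$ exactly when $b$ has rank one.

**Theorem 1 (Second-order isoperimetric inequality).** *For every $\eta>0$ there is $N_0$ such that, for $N\ge N_0$, every set $\Omega\subset SO(N)$ of volume $v\in[\eta,1-\eta]$ satisfies*
$$\operatorname{Per}(\Omega)\ge\sqrt{N-1}\,\varphi(\tau)\left(1+\frac{(\tau^2-1)\,p(\Omega)-\eta}{4N}\right).$$

**Theorem 2 (Phase transition).** *Fix $v\in(0,1)$. Then*
$$I(v)=\sqrt{N-1}\,\varphi(\tau)\left(1-\frac{\max\{1-\tau^2,0\}}{4N}+o\Big(\frac1N\Big)\right).$$

1. *If $|\tau|<1$, then for all sufficiently large $N$ the isoperimetric regions of volume $v$ are exactly the caps of that volume, up to null sets.*
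2. *If $|\tau|>1$, then for all sufficiently large $N$ no cap of volume $v$ is isoperimetric. Every sequence of isoperimetric regions of volume $v$ satisfies $p(\Omega_N)\to0$.*

*Each assertion is uniform for $v$ in compact subsets of its range.*

*Remark 3.* Give the Stiefel manifold $SO(N)/SO(N-j)$ its quotient metric. Taking preimages in $SO(N)$ preserves normalized volume and perimeter. Part 1 therefore holds in all these manifolds, with a threshold on $N$ independent of $j\ge1$.

The rest of this section studies $\mathbb Eq$, which controls the second derivative of the profile. We give an exact formula for it, evaluate the formula near a general half-space, and then evaluate it more precisely near a cap.

### 3.2 Decomposition of the curvature

Given a constant $H_0$, set $t=H_0/(N-2)$ and $H_1=H-H_0$. Following Section 2.2, write
$$A+t\,n\otimes n=\hat k+W,\qquad D=|A|^2-|\operatorname{ad}_nA|^2,\qquad\gamma=3\langle A,(n\otimes n)^{\rm alt}\rangle.$$

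**Lemma 4 (Curvature identity).** *For an admissible set,*
$$(N-3)(\mathbb Eq-q_{H_0})=\mathbb E\Big[(N-2)|W|^2+D+\big(\tfrac{N-8}2-H_0^2-2\lambda t^2\big)\rho-6|A^{\rm alt}|^2+(3H_0+2t)\gamma\Big]+\mathcal E,$$
*where $|\mathcal E|\le C\,\mathbb E[|H_1|(\sqrt N|A|+|H_0|+|H_1|)]$. Moreover, $|A^{\rm alt}|\le|W|+|t|\sqrt\rho$ and $|\gamma|\le2\sqrt\rho\,|A^{\rm alt}|$.*

The proof is in Appendix A.1. When $H_0=O(\sqrt N)$, the identity becomes
$$\mathbb Eq-q_{H_0}=\mathbb E\Big[|W|^2+\frac D{N-3}+\Big(\frac12-\frac{H_0^2}N\Big)\rho\Big]+O(N^{-1/2})\,\mathbb E[|W|^2+\rho]+\frac{\mathcal E}{N-3}.\tag{7}$$

**Corollary 5.** *There is an absolute constant $C_0$ such that $I(v)\ge\sqrt{\lambda-C_0}\,\varphi(\tau)-1/N$ for all $v$.*

*Proof.* Suppose that $H=H_0$ is constant, $|H|\le N$ and $\mathbb Eq\le N$. In Lemma 4 we have $D\ge-C|A|^2$, and the term containing $\gamma$ is $O(N(1+|W|))$. The term $H^2/(N-2)$ in $q_H$ compensates for $-H^2\rho/(N-3)$ up to $O(1)$. Hence $\mathbb Eq>\lambda-C_0$ for an absolute constant $C_0>0$.

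Let $\Psi(v)$ be the claimed lower bound, and suppose that $I-\Psi$ has a negative minimum. There $\Psi>0$, so $|\Psi'|\le\sqrt{3N\log N}$. Vary an isoperimetric region of this volume with normal speed $\chi_j$. The first and second variations give $H=\Psi'$ and $\mathbb Eq\le-I\Psi''\le\lambda-C_0$, a contradiction. ∎

### 3.3 Sets of nearly minimal perimeter

The next result is proved in Appendix B.

**Proposition 6 (Size of the barycenter).** *If $|\Omega_N|\to v\in(0,1)$ and $\operatorname{Per}(\Omega_N)\le(1+o(1))\sqrt N\varphi(\tau)$, then $\sqrt N\|b\|\ge\varphi(\tau)-o(1)$.*

For admissible sets, (4) turns this conclusion into $\|\mathbb E[Un]\|\ge1-o(1)$. That information suffices to evaluate (7).

**Proposition 7 (Curvature near a half-space).** *Let $\Omega_N$ be admissible sets with*
$$\operatorname{Per}(\Omega_N)\ge\sqrt N/C,\qquad\|\mathbb E[Un]\|\ge1-o(1),\qquad\mathbb Eq\le N+C,\qquad|H|\le C\sqrt N.$$
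*Suppose that $H_0^2/N\to\tau^2$ and $\mathbb EH_1^2\to0$. Then $\mathbb Eq\ge\lambda+(\tau^2-1)p(\Omega_N)-o(1)$.*

*Proof.* Put $M=-b/\|b\|$ and $f=f_M$, so that $\mathbb E[\partial_nf]\ge1-o(1)$. Since $\operatorname{div}\nabla^2f=-\frac N2\nabla f$, the divergence theorem for $\hat k_Mn$ gives
$$\mathbb E\langle A,\hat k_M\rangle=\tfrac N2\,\mathbb E[\partial_nf]+O(\sqrt N).$$
Here $\operatorname{tr}k=O(N^{-1/2})$ and $|\operatorname{tr}k_M|\le\sqrt N$, so $\mathbb E\operatorname{tr}kk_M\ge\frac12-o(1)$. The bound on $\mathbb Eq$ gives $\mathbb E\|k\|^2\le\frac12+o(1)$, while (2) gives $|\nabla f|^2+2\|k_M\|^2=2$. Expanding the squares, we obtain
$$\mathbb E\big[|n-\nabla f|^2+2\|k-k_M\|^2\big]\to0.\tag{8}$$

The function $g=\|Z^2\|$ is bounded and $C$-Lipschitz on $G$, and $\int_Gg^2=\int_Gf^2=1/N$. Therefore
$$\int_\Sigma g\,\partial_nf=\int_\Omega\big(\langle\nabla g,\nabla f\rangle-\lambda fg\big)=O(1).$$
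By (8), $\partial_nf\to1$ in mean, so $\mathbb E\|Z^2\|\to0$. Consequently, both $\Pi$ and $4k^2$ equal $ZZ^T+Z^TZ+o(1)$ in mean Frobenius norm. With $p=p(\Omega_N)$, it follows that
$$\mathbb E\rho=1-p+o(1),\qquad\mathbb E\operatorname{tr}k^2\Pi=\tfrac p2+o(1),\qquad\mathbb E\|k\|^2=\tfrac12+o(1).$$
Formula (1) and the identity $-\operatorname{ad}_n^2\xi=\hat\Pi\xi+2n\xi n$ give
$$D=N\operatorname{tr}k^2(\mathrm{Id}-\Pi)+O(\sqrt N)\big(1+\|k\|^2+|W|^2\big).$$
Substitute these estimates in (7). The errors involving $W$ are absorbed by $\mathbb E|W|^2$, and $\mathcal E=o(N)$. Thus
$$\mathbb Eq\ge N-2+\tau^2+(1-\tau^2)(1-p)-o(1),$$
which is the assertion. ∎

### 3.4 Rigidity near a cap

**Proposition 8 (Rigidity).** *Let $\Omega_N$ be isoperimetric regions with $\limsup H^2/N<1$. Suppose that the largest singular value of $\mathbb E[Un]$ is at least $1-o(1)$. Then $\Omega_N$ is a cap for all large $N$.*

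*Proof.* After an isometry, $\mathbb E[Un]$ is diagonal and its first entry is at most $-1+o(1)$. Let $e$ be the first coordinate vector, and write
$$x=U_{11}=\cos\theta,\qquad r=U^Te=xe+\sin\theta\,w,\qquad n_0=\nabla\theta=e\wedge w.$$
The set $\{x=\pm1\}$ has zero area in $\Sigma$. Put
$$c=\langle n,n_0\rangle,\qquad d=\mathbb E[1-c],\qquad\delta=\mathbb Eq-q_H.$$
Since $(Un)_{11}=-c\sin\theta$, we have $d\to0$. Suppose that $d>0$ along a subsequence. We will derive incompatible bounds on $\delta$.

Let $F=\operatorname{span}\{e,w\}$. Let $P$ be the projection of $\mathfrak g$ onto $F\wedge F^\perp$, and put $u=|Pn|$. Then $u^2\le2(1-c)$, and block multiplication gives
$$\langle a,n^ja'\rangle=\langle a,n_0^ja'\rangle+O(1-c)\qquad\text{for unit }a,a'\in F,\quad j\le4.\tag{9}$$
We take $H_0=H$, and define $\theta_H$ and $x_H$ by $t=\cot\theta_H$ and $x_H=\cos\theta_H$.

*Step 1: consequences of stability.* Write $\bar x=\mathbb Ex=\cos\bar\theta$. The tangential gradient of $x$ has squared length at most $2(1-c)$, so (6) gives $\operatorname{Var}x\le Cd/N$. By (4),
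$$\Delta_\Sigma r=-\lambda r+\Pi r+Hnr.\tag{10}$$
Averaging the first component and using (9), we find
$$(N-2)\bar x=H\,\mathbb E[c\sin\theta]+O(d).\tag{11}$$
It follows that $|\bar x-x_H|\le Cd/\sqrt N$ and $\mathbb E(x-x_H)^2\le Cd/N$.

The off-diagonal entries of $Un$ have mean zero. Appendix A.2 evaluates (5) on them and gives
$$0\le\sum_{j\ge2}\big[\mathcal Q((Un)_{1j})+\mathcal Q((Un)_{j1})\big]=\mathbb E\big[-\lambda(1+O(|x|))u^2+O(1-c)\big].\tag{12}$$
Since $\bar x\to0$ and $|x|u^2\le(|\bar x|+\varepsilon)u^2+(x-\bar x)^2/\varepsilon$, we conclude that
$$\mathbb Eu^2\le Cd/N.\tag{13}$$

For a second test function, fix a smooth $\vartheta(x)$ equal to $0$ for $|x|\le\frac14$ and to $\pi/2$ for $|x|\ge\frac12$. The map $T=(\cos\vartheta\,w,\sin\vartheta)$ is smooth and has unit length. Its ambient energy density is a function $J(x)$, equal to $(N-2)/(1-x^2)$ for $|x|\le\frac14$. The first three derivatives of $J$ are $O(N)$.

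The components of (10) orthogonal to $e$ show that $|\mathbb E[r-xe]|\le C\sqrt d/N$, because $\mathbb E[nr]$ is parallel to $e$. By (6), $\mathbb E\langle r,z\rangle^2\le C/N$ for every unit $z\perp e$. Now $\cos\vartheta\,w$ is the product of $r-xe$ and a fixed Lipschitz function of $x$. Cauchy–Schwarz in each direction $z$, together with $|\mathbb E\sin\vartheta|\le C\operatorname{Var}x$, gives $|\mathbb ET|\le C\sqrt d/N$. Applying (5) to $T-\mathbb ET$ therefore yields
$$\delta\le\mathbb EJ(x)-q_H+\frac{C\sqrt d}N\,\mathbb E|q-q_H|+\frac{Cd}N.\tag{14}$$

*Step 2: bounds of order $d$.* Set $\sigma=\sin\theta/\sin\theta_H$ and $t'=x/\sin\theta_H$. The smooth field $X_0=e\wedge r/\sin\theta_H=\sigma n_0$ has covariant derivative $\hat k_0$, where $k_0=(re^T+er^T)/(2\sin\theta_H)$. Define
$$Y=n-X_0,\qquad R=A+t\,n\otimes n-\hat k_0.$$
Then $\mathbb E|Y|^2=2d+o(d)$, $|n-n_0|\le2|Y|$, and $\nabla_\xi Y=R\xi$ for $\xi\perp n$. Also $\hat k_0n_0=t'n_0$, so $\mathbb E|Rn|^2\le Cd$.

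Since $R$ is symmetric and $\operatorname{ad}_Y$ is antisymmetric, (1) gives
$$\mathbb E|\partial Y|^2=\mathbb E|R|^2+Nd+o(Nd).\tag{15}$$
On the other hand, integration by parts, (9) and (10) give
$$\mathbb E|\partial Y|^2=\mathbb E\big[q+\langle2n-X_0,\Delta_\Sigma X_0\rangle\big]=\mathbb E\big[q+\lambda(|Y|^2-1)+(2-\sigma)(\sigma-Ht')\big]+O(\sqrt Nd).$$
The last product is a function of $x$ with value $\lambda-q_H$ at $x_H$. Taylor's formula and Step 1 yield
$$\mathbb E|\partial Y|^2=\delta+2Nd+o(Nd).\tag{16}$$
We also have
$$q-q_H=2\langle\hat k_0,R\rangle+|R|^2+O(N|x-x_H|),\qquad|\hat k_0|\le C\sqrt N.\tag{17}$$
Step 1 gives $\mathbb EJ(x)\le q_H+Cd$, so (14) implies $\delta\le Cd+C\,\mathbb E|R|^2/N$. Together with (15) and (16), this shows that $\delta\le Cd$ and $\mathbb E|R|^2\le CNd$.

To estimate $D$, let $K=-\operatorname{ad}_n^2$ and $A_0=\hat k_0-t'n_0\otimes n_0$. We have $-\operatorname{ad}_{n_0}^2=P$ and $A_0=P\hat k_0$. The operator $R_1=A-A_0$ satisfies $\mathbb E|R_1-R|^2\le Cd$. If $a\in F$ is a unit vector and $z$ runs over an orthonormal basis of $F^\perp$, then
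$$\sum_z|\operatorname{ad}_n(a\wedge z)|^2=(N-2)|na|^2+O(1-c).$$
Expanding $D=\operatorname{tr}A(1-K)A$, we obtain
$$D=(N-2)\operatorname{tr}k_0^2(\mathrm{Id}-\Pi)+2\langle R_1,(P-K)A_0\rangle+|R_1|^2-|\operatorname{ad}_nR_1|^2+O(1-c).\tag{18}$$
The component of $n$ in $\Lambda^2F^\perp$ acts on $F\wedge F^\perp$ with Hilbert–Schmidt norm $O(|Y|)$. The rest of $n-n_0$ has length at most $u+1-c$. Hence
$$|(P-K)A_0|\le C\sqrt N(u+1-c)+C|Y|.\tag{19}$$
By (9), (18) and (19), $\mathbb E|D|\le CNd$. Block multiplication also gives
$$\rho=4(1-c)+O\big((1-c)^2+u^2\big).\tag{20}$$
Now (7) implies $\delta\ge\frac12\mathbb E|W|^2-Cd$. Since $R$ and $A+t\,n\otimes n$ have the same component $W$, we conclude from (3), (15) and (16) that
$$|\delta|+\mathbb E|R|_{\rm op}^2\le Cd,\qquad\mathbb E|R|^2=Nd+o(Nd).\tag{21}$$

*Step 3: location of the energy.* We have $|\nabla|Y||\le|R|_{\rm op}$, so (6) and (21) give $\operatorname{Var}|Y|\le Cd/N$. As $|Y|^2\le5$,
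$$\mathbb E|Y|^4\le C(d^2+d/N)=o(d),\qquad\text{and hence}\qquad\mathbb E(1-c)^2=o(d).\tag{22}$$

Let $n'$ be obtained from $n$ by setting its first row and column to zero. Then
$$|Y|^2=|n'|^2+|Ye|^2,\qquad|\partial Y|^2=|\partial n'|^2+|\partial(Ye)|^2.$$
Since $|Ye|\le u+|c-\sigma|$, we have $\mathbb E|Ye|^2=o(d)$ and $\mathbb E|n'|^2=2d+o(d)$. Multiply $\Delta_\Sigma n'=-qn'$ by $\chi n'$, where $\chi=1-|Y|^2/5$. This gives
$$\mathbb E[\chi|\partial n'|^2]=\mathbb E[\chi q|n'|^2]-\tfrac12\mathbb E\langle\nabla\chi,\nabla|n'|^2\rangle.$$
The last term is bounded by $C\,\mathbb E[|R|_{\rm op}^2+|Y|^2]=O(d)$. Also $q\ge N-C-C\sqrt N|R|$, because $|\hat k_0|^2\ge(N-2)/2$. By (21) and (22), the right side is at least $2Nd-o(Nd)$. Comparison with (16) yields
$$\mathbb E\big[|Y|^2|\partial Y|^2+|\partial(Ye)|^2\big]=o(Nd).$$

We return to covariant derivatives, using (1), (22) and $\sum_i|[\xi_i,Y]e|^2\le C(N|Ye|^2+|Y|^2)$. We find
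$$\mathbb E[|Y|^2|R|^2]=o(Nd),\qquad\mathbb E\sum_i|(R\xi_i)e|^2=o(Nd).$$
The isometry $U\mapsto U^T$ preserves our normalization and exchanges the roles of $e$ and $r$. Thus the second estimate also holds with $r$ in place of $e$. Since $|r-w|^2\le Cx^2\le C(|Y|+1/N)$, it holds with $w$ as well. Therefore
$$\mathbb E|PR|^2=o(Nd),\qquad\mathbb E|\operatorname{ad}_nR_1|^2=o(Nd).\tag{23}$$

*Step 4: the two bounds on $\delta$.* The matrix $k_0^2$ is supported on $F$, where it equals $\frac14\mathrm{Id}+O(|x|+|x_H|)$. The compression of $\mathrm{Id}-\Pi$ to $F$ is $O(1-c)$ and has trace $2(1-c^2)-u^2$. Thus the first term of (18) has mean $Nd+o(Nd)$. Its second and fourth terms have mean $o(Nd)$ by (13), (19), (22) and (23). With (21), this gives $\mathbb ED=2Nd+o(Nd)$. Since $\mathbb E\rho=4d+o(d)$, formula (7) yields
$$\delta\ge4(1-H^2/N)\,d-o(d).\tag{24}$$

For the upper bound, multiply the first component of (10) by $x-\bar x$ and integrate:
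$$\lambda\operatorname{Var}x\le2d+\mathbb E\big[(x-\bar x)(e^T\Pi r+Hc\sin\theta)\big]=2d+o(d).$$
The last equality follows from (9), (22) and Cauchy–Schwarz. Applying (6) to $(x-\bar x)^2$ gives $\mathbb E(x-\bar x)^4\le Cd/N^2$, so $N\,\mathbb E|x-\bar x|^3=o(d)$. Moreover, (11) gives $(N-2)\cot\bar\theta=H(1-d)+o(\sqrt Nd)$. Since $J''(\bar x)=2N+O(1)$, Taylor's formula shows that
$$\mathbb EJ(x)\le J(\bar x)+2d+o(d)=q_H+2(1-H^2/N)\,d+o(d).$$
By (17), (21) and (23), $\mathbb E|q-q_H|=o(N\sqrt d)$. Hence (14) becomes
$$\delta\le2(1-H^2/N)\,d+o(d),$$
which contradicts (24).

We have shown that $d=0$ for large $N$. Then $\operatorname{Var}x=0$, so $\partial\Omega_N$ lies in a level set of $U_{11}$. The complement of this level set has two connected components, both caps, and $\Omega_N$ is one of them. ∎

## 4 Conclusions

For large $N$, caps solve the isoperimetric problem in $SO(N)$ at every fixed volume between $\Phi(-1)\approx0.159$ and $\Phi(1)\approx0.841$. Outside the closed interval they lose at relative order $1/N$, and sublevel sets of the trace attain the profile to that order.

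We have not identified the exact minimizers for $|\tau|\ge1$. In particular, we do not know whether they are translates of conjugation-invariant sets when $|\tau|>1$. The proof gives no explicit threshold on $N$, and it does not cover volumes tending to zero.

## Appendix A. Divergence identities

### A.1 Proof of the curvature identity

Consider either a gradient field $X$ on $G$ or the normal $X=n$ on $\Sigma$. Let $B=\nabla X$, and let $(\xi_i)$ be an orthonormal frame of the manifold in question. Define a field $V$ by
$$\langle V,\zeta\rangle=\sum_j\langle[\zeta,\xi_j],[X,B\xi_j]\rangle.$$
By (1), $|V|\le C\sqrt N|X||B|$. We compute its divergence in a frame that is geodesic at the point considered.

Differentiating $X$ gives
$$\mathcal R(B):=\sum_{i,j}\langle[\xi_i,\xi_j],[B\xi_i,B\xi_j]\rangle=\|S(B)\|^2-\sum_{a,b,c,d}B_{abcd}B_{bcda}.$$
The last quadratic form equals $2|B|^2$ on tensors satisfying the Bianchi identity and $-4|B|^2$ on four-forms, with no cross term. Hence
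$$\mathcal R(B)=\|S(B)\|^2-2|B|^2+6|B^{\rm alt}|^2.\tag{25}$$
Differentiating $B\xi_j$ produces only the antisymmetric part of the second derivative of $X$. Its contribution is $-\frac18\sum_{i,j}|\operatorname{ad}_X[\xi_i,\xi_j]|^2$. On $G$ we therefore have
$$\operatorname{div}V=\mathcal R(B)-\tfrac12(N-2)^2|X|^2.\tag{26}$$

On $\Sigma$, put $K=-\operatorname{ad}_n^2$. Omitting $n$ from the frame adds $\frac14\operatorname{tr}K^2$. The relation $\nabla_{\xi_i}\xi_j=-A_{ij}n$ adds $|\operatorname{ad}_nA|^2$. Summing over the roots of $\mathfrak{so}(N)$ gives $\operatorname{tr}K^2=(N-8)\operatorname{tr}n^4+3(\operatorname{tr}n^2)^2$. Since $\langle V,n\rangle=\langle A,K\rangle$, the divergence theorem yields
$$\mathbb E\big[\mathcal R(A)+|\operatorname{ad}_nA|^2-H\langle A,K\rangle\big]=\tfrac12(N-2)(N-3)+\tfrac12(N-8)\,\mathbb E\rho.\tag{27}$$

The operator $\xi\mapsto n\xi n+\langle n,\xi\rangle n$ has components $n_{ab}n_{cd}-n_{ac}n_{bd}+n_{ad}n_{bc}$. It thus equals $3(n\otimes n)^{\rm alt}$, and its squared norm is $3\rho$. This proves the two pointwise bounds of Lemma 4, and gives $\langle A,K\rangle=\operatorname{tr}\Pi S(A)+2\gamma$. The divergence theorem for the field $n^3$ gives
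$$\mathbb E\operatorname{tr}\Pi S(A)=\mathbb E[H(1-\rho)+\gamma].\tag{28}$$
Finally, $S(n\otimes n)=\Pi$. Applying (3) to $A+t\,n\otimes n$, we find
$$\|S(A)\|^2=(N-2)(|A|^2+t^2-|W|^2)+\frac{2(\lambda t+H_1)^2}\lambda-2t\operatorname{tr}\Pi S(A)-2t^2(1-\rho).$$
Substituting this, (25) and (28) in (27) proves Lemma 4. The terms containing $H_1$ make up $\mathcal E$, and are bounded using $|K|\le C\sqrt N$. ∎

### A.2 Second variation along gradient fields

Suppose that $H$ is constant. For a smooth function $f$ on $G$, put $X=\nabla f$, $B=\nabla^2f$ and $\psi=\partial_nf$. We claim that
$$\mathcal Q(\psi)=\mathbb E\big[\psi\,\partial_n\Delta f-B(n,n)\Delta f+2|Bn|^2-B(n,n)^2-(\nabla_XB)(n,n)\big].\tag{29}$$
Write $\kappa=(N-2)/2$ and $g=\partial_n\Delta f+\kappa\psi-(\nabla_nB)(n,n)$. The Codazzi equation gives
$$\Delta_\Sigma\psi+q\psi=g+\kappa\psi-HB(n,n)+2\langle A,B\rangle.$$
The divergence theorem for $\psi Bn$ and for $B(n,n)X$ shows that both of the following expressions have mean $\mathbb E[H\psi B(n,n)]$:
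$$\langle AX,Bn\rangle+|Bn|^2-B(n,n)^2+\psi\langle A,B\rangle+\psi g,$$
$$B(n,n)(\Delta f-B(n,n))+(\nabla_XB)(n,n)-\psi(\nabla_nB)(n,n)+2\langle AX,Bn\rangle.$$
Eliminating the terms containing $A$ proves (29).

Now use the notation of Proposition 8, and take $f=e^TUz=r\cdot z$. Then $X=r\wedge z$, and (2) gives
$$\psi=r^Tnz,\qquad B(n,n)=-r^T\Pi z,\qquad Bn=-\tfrac12(nr\wedge z+nz\wedge r),$$
$$(\nabla_XB)(n,n)=-(z-(r\cdot z)r)^T\Pi z-\tfrac12\big(|nr\wedge z|^2-|nz\wedge r|^2\big).$$
Summed over an orthonormal basis of vectors $z$, the integrand of (29) equals
$$-\lambda|nr|^2+2-|\Pi r|^2=-\lambda|nr|^2+1+O(1-c).$$
By (9), the term with $z=e$ equals $-\lambda(c^2\sin^2\theta+x\,r^T\Pi e)+1+O(1-c)$.

Let $u_e$ and $u_w$ be the projections of $ne$ and $nw$ onto $F^\perp$, so that $u^2=|u_e|^2+|u_w|^2$. The sum over $z\perp e$ is then
$$-\lambda\big(\sin^2\theta\,|u_w|^2+x\sin\theta\,u_e\cdot u_w\big)+O(1-c)=-\lambda\big(|u_w|^2+O(|x|)u^2\big)+O(1-c).$$
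Transposition exchanges $e$ and $r$, and replaces $w$ by $\sin\theta\,e-xw$. For the first column of $Un$, it gives the last expression with $u_e$ in place of $u_w$. Adding the two proves (12). ∎

## Appendix B. Proof of the barycenter estimate

We prove Proposition 6. In this appendix the metric is multiplied by $N$, so that the Laplacian is $L=\Delta/N$ and the Ricci curvature is $\kappa=\frac12-\frac1N$. Perimeters still refer to the original metric. Write $e^{sL}\mathbf 1_{\Omega_N}=\Phi(y)$, and put
$$X=\nabla y,\quad B=\nabla^2y,\quad\Gamma=|X|^2,\quad\Lambda=\sqrt{1+\Gamma},\quad\omega=\varphi(y)/\Lambda.$$
The Bakry–Ledoux gradient estimate [1] states that $\Gamma\le\kappa/(e^{2\kappa s}-1)$.

Let $\mathcal B(s)=\int\varphi(y)\Lambda$. Since $\partial_sy=Ly-y\Gamma$, Bochner's formula gives
$$-\mathcal B'(s)=\int\omega\Big(|B|^2-(1-\kappa)\Gamma-\frac{|BX|^2}{\Lambda^2}\Big).\tag{30}$$
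In particular, $\mathcal B'\le\min\{\mathcal B,\sup\Gamma\}$. The heat flow does not increase total variation, so $\limsup_{s\to0}\mathcal B(s)\le\operatorname{Per}(\Omega_N)/\sqrt N$. Also $\mathcal B(\infty)=\varphi(\tau)+o(1)$. For fixed small $\varepsilon>0$, it follows that
$$\mathcal B(\varepsilon)-\mathcal B(1/\varepsilon)\le C\varepsilon+o(1).\tag{31}$$

On the interval $\mathcal I=[\varepsilon,1/\varepsilon]$, the function $\Gamma$ is bounded uniformly in $N$. Gaussian concentration and $\int\Phi(y)\to v$ bound all moments of $y$ there. Direct differentiation gives
$$(L-\partial_s)\big((1+y^2)\Gamma\big)\ge(1+y^2)|B|^2-C(1+y^4)\Gamma^2,$$
and consequently
$$\int_{\mathcal I}\int(1+y^2)|B|^2\le C_\varepsilon.\tag{32}$$

Decompose $B=\hat k+W$. We combine (3), (25) and (26), and remove the term $(\operatorname{tr}B)^2$ by means of
$$\operatorname{div}\big((\operatorname{tr}B)X-BX\big)=(\operatorname{tr}B)^2-|B|^2-\kappa\Gamma.$$
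After rescaling, this produces a field $V'$ with
$$\operatorname{div}V'=|B|^2-|W|^2-\tfrac12\Gamma+O\Big(\frac{\Gamma+|B|^2}N\Big),\qquad|V'|\le\frac{C|X||B|}{\sqrt N}.\tag{33}$$
By (32), the integral of $\omega\operatorname{div}V'$ over $\mathcal I\times G$ tends to zero. By (3), $|BX|^2\le\Gamma|W|^2+C\Gamma|B|^2/\sqrt N$. Thus (30) and (31) give
$$\limsup_N\int_{\mathcal I}\int\omega\,|W|^2/\Lambda^2\le C\varepsilon.$$
The left side can only increase as $\varepsilon$ decreases, so it is zero for every $\varepsilon$. The weight $\omega/\Lambda^2$ is bounded below where $|y|$ is bounded, and (32) controls the remaining region. Hence $\int_{\mathcal I}\int|W|^2\to0$.

Now integrate (33) without a weight, and use $\int|B|^2=\int((Ly)^2-\kappa\Gamma)$. We obtain
$$\int_{\mathcal I}\int\Big((Ly)^2-\frac\lambda N\Gamma\Big)\to0.$$
All eigenvalues of $-L$ beyond $\lambda/N$ are at least $3/2$. We can therefore choose times $s_N\in[\varepsilon,2\varepsilon]$ at which
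$$y=m_N+a_N\sqrt Nf_{M_N}+o(1)\quad\text{in }L^2,$$
where $\|M_N\|=1$. Along a subsequence, $m_N\to m$ and $a_N\to a\ge0$.

The functions $\sqrt Nf_{M_N}$ converge in law to a standard normal variable. Indeed, in the original metric $|\nabla f_M|^2=1-\operatorname{tr}Z^2$ is $C$-Lipschitz with mean $\lambda/N$, so it tends to $1$ in $L^2$. Integrating $\Delta f_M=-\lambda f_M$ by parts then gives the Gaussian Stein identity in the limit.

It follows that $m=\tau\sqrt{1+a^2}$ and that
$$\int\varphi(y)\to\frac{\varphi(\tau)}{\sqrt{1+a^2}},\qquad\int\Phi(y)\sqrt Nf_{M_N}\to\frac{a\,\varphi(\tau)}{\sqrt{1+a^2}}.$$
The first integral is $O(\sqrt\varepsilon)$, since it vanishes at $s=0$ and its time derivative is $\int\varphi(y)\Gamma\le\mathcal B(s)/\sqrt{2s}$. Hence $a/\sqrt{1+a^2}\ge1-C\varepsilon$. The second integral is at most $\sqrt N\|b\|$, because $f_{M_N}$ is an eigenfunction. The argument applies to every subsequence, and letting $\varepsilon\to0$ completes the proof. ∎

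## Appendix C. Proofs of the main results

### C.1 Proof of the second-order inequality

Fix $\varepsilon>0$, and define
$$\Psi(v,p)=\sqrt\lambda\,\varphi(\tau)\Big(1+\frac\beta N\Big),\qquad\beta=\frac{p(\tau^2-1)}4-\varepsilon(\tau^4+10).$$
With primes denoting derivatives in $\tau$, we have, for bounded $\tau$,
$$-\Psi\Psi_{vv}=\lambda+2\beta+\tau\beta'-\beta''+O(1/N)\le\lambda+p(\tau^2-1)-14\varepsilon+O(1/N).\tag{34}$$
Put $\mathcal F(\Omega)=\operatorname{Per}(\Omega)-\Psi(|\Omega|,p(\Omega))$. By Corollary 5, if $\tau_*$ is a sufficiently large constant, then for large $N$ we have $\mathcal F>0$ on sets with $|\tau|=\tau_*$. It suffices to prove that $\mathcal F\ge0$ on sets with $|\tau|\le\tau_*$ for large $N$.

Suppose that this fails along a sequence of dimensions. In each of them, take an $L^1$ limit $\Omega$ of a minimizing sequence, and pass to a subsequence along which the volumes converge. Corollary 5 and lower semicontinuity give $\operatorname{Per}(\Omega)=(1+o(1))\sqrt N\varphi(\tau)$. Proposition 6 then gives $\|b\|\ge1/(C\sqrt N)$. In particular, $p$ is a smooth function of the barycenter near $\Omega$. Thus $\Omega$ is a minimizer, with $\mathcal F(\Omega)<0$ and $|\tau|<\tau_*$.

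The penalty is locally Lipschitz in $L^1$, so the regularity theory of Section 2.3 applies. The Euler–Lagrange equation is $H=H_0+H_1$, where
$$H_0=\Psi_v,\qquad H_1=f_{M'},\qquad M'=\Psi_p\nabla_bp.$$
Here $H_0^2/N=\tau^2+o(1)$ and $\Psi_p=O(N^{-1/2})$. Hence $\|M'\|\le C$ and $|H|\le C\sqrt N$. Multiplying the equation for $\Delta_\Sigma H_1$ from (4) by $H_1$, we get
$$\lambda\,\mathbb EH_1^2\le C+C\sqrt N\,\mathbb E|H_1|,$$
so $\mathbb EH_1^2=O(1/N)$.

Vary $\Omega$ with normal speed $\chi_j$, and let $j\to\infty$. Write $\mathcal P=\operatorname{Per}(\Omega)$ and $\dot b=\int_\Sigma U$. Nonnegativity of the second variation and Fatou's lemma give
$$\mathcal P\,\mathbb Eq\le-\int_\Sigma\partial_nH_1-\Psi_{vv}\mathcal P^2-2\Psi_{vp}\mathcal P\,\nabla_bp\cdot\dot b-\Psi_p\nabla_b^2p(\dot b,\dot b).$$
In particular, $\Omega$ is admissible.

The function $p$ is homogeneous of degree zero in $b$. By (4), the first term on the right therefore vanishes. Averaging the second equation in (4) gives $\dot b=H_0b+O(\mathcal P/N)=H_0b+O(\|b\|)$. Homogeneity now shows that $\nabla_bp\cdot\dot b=O(1)$ and $\nabla_b^2p(\dot b,\dot b)=O(\sqrt N)$. The last two terms are thus $O(1)$. Since $\mathcal P<\Psi$ and $\Psi_{vv}<0$, (34) gives
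$$\mathbb Eq\le\lambda+(\tau^2-1)p(\Omega)-14\varepsilon+o(1).$$
All hypotheses of Proposition 7 hold, and its conclusion contradicts this inequality. ∎

### C.2 Proof of the phase transition

We first compute the perimeter of a cap. The angle $\theta$ has density proportional to $\sin^{N-2}\theta$. For bounded $z$, the variable $\sqrt{N-2}\,(\theta-\pi/2)$ therefore has density and distribution function
$$\varphi(z)\Big(1+\frac{3-z^4}{12N}\Big)+O(N^{-2}),\qquad\Phi(z)+\frac{z^3+3z}{12N}\varphi(z)+O(N^{-2}).$$
Eliminating $z$, we find that a cap of volume $v$ has perimeter
$$\sqrt\lambda\,\varphi(\tau)\Big(1+\frac{\tau^2-1}{4N}+O(N^{-2})\Big).\tag{35}$$

Next, let $f=\operatorname{tr}U$, and let $j$ be its density. The coarea formula, Cauchy–Schwarz and $\Delta f=-\lambda f$ give, for almost every $s$,
$$\operatorname{Per}\{f<s\}^2\le\lambda\,j(s)\,\Big|\int_{\{f<s\}}f\Big|.$$
The law of $f$ under Haar measure on $SO(N)$ converges to the standard normal law in total variation, faster than every power of $1/N$ [13, 9]. We can thus choose $s=\tau+O(N^{-3})$ with $j(s)\le\varphi(s)+N^{-2}$. The set $\{f<s\}$ has volume $v+O(N^{-3})$. Since $\int f^2=1$, the last integral is $-\varphi(s)+O(N^{-2})$. By concavity, $I$ is $O(\sqrt N)$-Lipschitz near $v$. Hence
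$$I(v)\le\sqrt\lambda\,\varphi(\tau)\big(1+O(N^{-2})\big).\tag{36}$$

Theorem 1, (35) and (36) prove the expansion of the profile. If $|\tau|>1$, comparison of (35) and (36) excludes the caps. Theorem 1 and (36) then force $p(\Omega_N)\to0$ for isoperimetric regions, proving part 2.

If $|\tau|<1$, Theorem 1 and (35) force $p(\Omega_N)\to1$. By Proposition 6 and (4), the largest singular value of $\mathbb E[Un]$ is at least $1-o(1)$. The concave functions $I/\sqrt N$ converge locally uniformly to $\varphi\circ\Phi^{-1}$, so their supergradients converge and $H/\sqrt N\to-\tau$. Proposition 8 shows that $\Omega_N$ is a cap for large $N$. Minimizers exist and all caps of a given volume are congruent, so part 1 follows.

Every step also applies to a convergent sequence of volumes, which gives the stated uniformity. ∎
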